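\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\IS}{\textsc{Independent Set}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\type}{\operatorname{type}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Independent Set is Fixed-Parameter Tractable\\ when Excluding a Path of Cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The clique blow-up $H(t)$ of a graph $H$ is obtained by substituting a clique of size $t$ for every vertex. Bonnet, Bousquet, Thomass\'e, and Watrigant conjectured in 2019 that \IS{} is fixed-parameter tractable on graphs that exclude a fixed clique blow-up of a path as an induced subgraph.

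We prove this conjecture. As a consequence, we classify the parameterized complexity of \IS{} on $H(t)$-free graphs for every graph $H$ and every $t\ge4$. The problem is fixed-parameter tractable if identifying true twins turns $H$ into a disjoint union of paths, and it is W[1]-hard otherwise.
\end{abstract}

\section{Introduction}

Deciding whether a graph has an independent set of size $k$ is the prototypical W[1]-hard problem, and much work asks which forbidden patterns make it fixed-parameter tractable (FPT). Dreier, M\"ahlmann, and Siebertz~\cite{DMS} answered this for every combination of semi-induced matchings, co-matchings, and half-graphs. Their hard instances, like those in~\cite{BBCTW}, consist of large cliques. A solution selects one vertex from each clique, and the selections are passed along chains of cliques. Are long chains of cliques necessary for hardness?

The question has a precise form. Let $H(t)$ arise from $H$ by replacing each vertex with a clique of size $t$ and each edge with a complete bipartite graph. Let $P_\ell$ be the path on $\ell$ vertices. A graph is \emph{$H$-free} if it has no induced copy of $H$. Bonnet, Bousquet, Thomass\'e, and Watrigant~\cite{BBTW} conjectured that \IS{} is FPT on $P_4(t)$-free graphs. As ``a far more distant milestone'', they conjectured the same for $P_\ell(t)$-free graphs for all $\ell$ and $t$~\cite[Conjecture~2]{BBTW}, noting that even the case $\ell=7$, $t=1$ was open.

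\subsection*{Contribution 1: Tractability for paths of cliques}

We prove the general conjecture.

\begin{theorem}\label{thm:main}
For all $\ell,t\in\mathbb N$ there are a constant $c$, a computable function $f$, and a deterministic algorithm that decides in time $f(k)\cdot n^c$ whether a given $n$-vertex $P_\ell(t)$-free graph has an independent set of size $k$.
\end{theorem}

In the language of~\cite{DMS}, the theorem applies to every class that excludes, as a semi-induced subgraph, a path whose vertices are replaced by independent sets of size $t$. This includes all matching-free and all biclique-free classes. Taking complements gives the corresponding result for \textsc{Clique}. Our proof uses compactness and gives no explicit bounds on $c$ or $f$.

\subsection*{Contribution 2: A classification of clique blow-ups}

Two vertices are \emph{true twins} if they have the same closed neighborhood. Let $H^\circ$ be obtained from $H$ by keeping one vertex from each class of true twins.

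\begin{theorem}\label{thm:dich}
Let $H$ be a graph and $t\ge4$. On $H(t)$-free graphs, \IS{} is FPT if $H^\circ$ is a disjoint union of paths, and W[1]-hard otherwise.
\end{theorem}

\subsection*{Overview of the proof}

Fix a solution $(x_1,\dots,x_k)$. A \emph{container} gives a list of candidates for each $x_i$. The algorithm tries all containers that can be computed in polynomial time from $O(\log n)$ bits of advice. Each container defines a graph on $[k]$, which records the pairs of lists that interact densely. Different components of this graph can be solved separately. Two facts are needed to turn this into an algorithm.

First, we need containers that split $[k]$ into components (Section~\ref{sec:havens}). The obstruction is a \emph{haven}, a consistent choice of one component for every container. Inside a haven we find a second haven that is non-adjacent to a small connected family of cliques. Repeating this step builds an induced $P_\ell(t)$. The main difficulty is that solution vertices cannot serve on this path, since they need not have large cliques of twins. We overcome it with fractional edge covers and a fixed-point argument.

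Second, the advice must not accumulate during the recursion, as this would lead to an exponent that grows with $k$. In Section~\ref{sec:key} we show that unavoidable accumulation also produces an induced $P_\ell(t)$.

\subsection*{Related work}

\paragraph{Connections to $H$-free graphs.}
Dabrowski et al.~\cite{DLMR} began the parameterized study of \IS{} on $H$-free graphs. The closest earlier results give tractability when $H$ is a disjoint union of cliques or $P_3(t)$~\cite{BBCTW}, and when $H$ is a four-vertex path in which all vertices but one end are blown up~\cite{BBTW}. The hardness part of Theorem~\ref{thm:dich} is a simple variant of the reductions in~\cite{BBCTW,DMS}.

\paragraph{Connections to excluded paths.}
On $P_\ell$-free graphs, \IS{} is solvable in polynomial time for $\ell\le6$~\cite{LVV,GKPP} and in quasi-polynomial time for all $\ell$~\cite{GL}. See~\cite{CR} for recent progress when an induced biclique is also excluded. For $\ell,t\ge2$, the $P_\ell(t)$-free graphs include all triangle-free graphs, so the problem is NP-hard there. From this area we borrow Gy\'arf\'as' path argument~\cite{Gya} and the idea of containers~\cite{ACPRT}. The maximal set chosen in Claim~\ref{cl:round} is inspired by Farber's argument for $2K_2$-free graphs~\cite{Far}.

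\paragraph{Connections to width measures.}
Havens originate in the work of Seymour and Thomas on treewidth~\cite{ST}. The enumeration of partial solutions through fractional edge covers is due to Grohe and Marx~\cite{GM}. We measure a separation by a time-bounded description length, in the spirit of Levin~\cite{Lev}.

\section{Preliminaries}

Fix $\ell\ge3$ and $t$. A constant is \emph{absolute} if it depends only on $\ell$ and $t$. Let $q=100\ell$, and let $\tau$ be a sufficiently large absolute constant.

Two cliques are \emph{joined} if their union is a clique. Two vertex sets are \emph{apart} if they are disjoint and have no edges between them. A \emph{rope} is a nonempty family of at most $q$ cliques of size $\tau$ that is connected under the relation of being joined. Two ropes are joined if some of their cliques are joined, and apart if their unions are apart.

\begin{lemma}\label{lem:rope}
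A $P_\ell(t)$-free graph has no sequence of $\ell$ ropes in which consecutive ropes are joined and all other pairs are apart.
\end{lemma}
\begin{proof}
As $\tau$ is large, the bipartite Ramsey theorem lets us shrink the at most $\ell q$ cliques to disjoint $t$-cliques, any two of which are joined or apart. The graph of joined pairs is connected, and its edges lie within one rope or between consecutive ropes. A shortest path from the first rope to the last gives an induced $P_\ell(t)$.
\end{proof}

We will find such sequences with the following counting lemma.

\begin{lemma}\label{lem:walk}
Let $N$ be large in terms of $r,r',L\in\mathbb N$ and $\gamma>0$. Let $\mathcal J$ be a family of at least $\gamma\binom Nr$ subsets of $[N]$ of size $r$. Suppose each $J\in\mathcal J$ has a marked pair of elements and a superset $J^+$ of size at most $r'$. Then there are $J_1,\dots,J_L\in\mathcal J$ and distinct $j_0,\dots,j_L$ such that $\{j_{s-1},j_s\}$ is the marked pair of $J_s$ and
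\[
J_s^+\cap J_{s'}=\{j_{s-1},j_s\}\cap\{j_{s'-1},j_{s'}\}\qquad\text{for }s\ne s'.
\]
\end{lemma}
\begin{proof}
The marked pairs form a multigraph with $\Omega(N^r)$ edges and multiplicities $O(N^{r-2})$. It has a subgraph of minimum degree $\Omega(N^{r-1})$, and hence $\Omega(N^{1+L(r-1)})$ walks of length $L$. In a walk violating the conclusion, once a suitable $J_s$ is fixed, one of the remaining choices of an element is confined to $J_s^+$. So there are only $O(N^{L(r-1)})$ such walks.
\end{proof}

Unless stated otherwise, we apply the lemma with $J^+=J$.

\section{Hardness of Independent Set for the remaining blow-ups}

\begin{proof}[Proof of Theorem~\ref{thm:dich}, assuming Theorem~\ref{thm:main}]
If $H^\circ$ is a disjoint union of paths, then $H(t)$ is an induced subgraph of a clique blow-up of a path, and Theorem~\ref{thm:main} applies. Otherwise $H^\circ$ contains a cycle or an induced claw.

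Write an instance of the W[1]-hard problem \textsc{Multicolored Clique}~\cite{book} as a binary constraint system. There is a variable for each color, ranging over vertices, and a variable for each pair of colors, ranging over edges. The constraints express incidence. By adding copies of variables, linked by equality constraints, we make the constraint graph $\Gamma$ subcubic and of girth greater than $|V(H)|+3$. If $H^\circ$ has no cycle, we further replace each variable of degree three by a triangle of equal copies, one for each of its constraints. This makes $\Gamma$ claw-free. In both cases $\Gamma$ is $K_4$-free and $H^\circ$-free, and its size depends only on $H$ and the number of colors. No constraint allows all four pairs of a $2\times2$ rectangle.

Let $G$ have a clique of values for each variable, and an edge for each forbidden pair of values. The solutions of the system are the independent sets of size $|V(\Gamma)|$. Suppose $G$ has an induced $H(t)$. The clique replacing $v\in V(H)$ involves at most three variables, so it contains two values of some variable $\varphi(v)$. Adjacent vertices of $H$ have equal or adjacent images. Non-adjacent vertices have distinct non-adjacent images, by the rectangle property. Hence $\varphi$ embeds $H^\circ$ as an induced subgraph of $\Gamma$, a contradiction.
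\end{proof}

\section{FPT Independent Set for $P_\ell(t)$-free classes}

In this section we state our key lemma and derive Theorem~\ref{thm:main} from it.

\subsection{Instances and containers}

It suffices to handle graphs that are very large compared with $k$. To avoid a hierarchy of Ramsey thresholds, we let $n$ be a nonstandard integer. See~\cite{Kaye} for background.

An \emph{instance} consists of a countable nonstandard model $\mathcal M$ of Peano arithmetic (PA) and a $P_\ell(t)$-free graph $G$ coded in $\mathcal M$, whose number $n$ of vertices is nonstandard and whose independence number $k$ is standard. All vertex sets and programs are coded in $\mathcal M$. A set is \emph{finite} if its size is standard and \emph{infinite} otherwise. The finite combinatorics that we apply to $G$ is provable in PA. For example, every infinite vertex set contains an infinite clique. Elements of $[k]$ are called \emph{indices}. Sets of indices, and distributions on them, are ordinary finite objects.

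Let $x=(x_1,\dots,x_k)$ be the lexicographically first tuple of $k$ distinct pairwise non-adjacent vertices. A \emph{container} is a tuple $X=(X_1,\dots,X_k)$ of vertex sets, called \emph{lists}, with $x_i\in X_i$. Inclusion and intersection of containers are coordinatewise.

The \emph{cost} of an object is the least standard integer $c\ge1$ such that some RAM program of length at most $c\log n$ computes it from $G$ in $n^c$ steps. We only consider containers that have a cost. A standard amount of advice is negligible, even if it depends on $k$. Naming a vertex costs $O(1)$, and $\cost(X\cap X')\le\cost(X)+\cost(X')+O(1)$, with absolute constants.

A \emph{witness} for vertex sets $A,B$ is a pair of disjoint joined $\tau$-cliques, one in $A$ and one in $B$. The sets \emph{touch} if they have infinitely many pairwise disjoint witnesses. If they do not touch, then $A\cap B$ is finite, and for some standard $r$ there is no $K_{r,r}$ between them. Let $D(X)$ be the graph on $[k]$ in which distinct $i,j$ are adjacent if $X_i$ and $X_j$ touch. Shrinking $X$ can only remove edges of $D(X)$.

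A set of indices is \emph{$C$-separable} if it is a union of components of $D(X)$ for some $X$ of cost at most $C$. The \emph{$C$-solved} sets form the smallest family that contains all singletons, and that contains every $C$-separable subset of the union of two of its members.

\begin{lemma}[Key lemma]\label{lem:key}
There is an absolute constant $C$ such that $[k]$ is $C$-solved in every instance.
\end{lemma}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $R\subseteq[k]$ we keep a pool of tuples indexed by $R$. Initially, the pools of singletons contain all vertices and the other pools are empty. We perform $2^k$ rounds.

In each round and for each $R$, we list the independent $R$-tuples that can be assembled coordinatewise from two pooled tuples. We then try every program of length at most $C\log n$ that outputs a tuple $X$ of vertex sets within $n^C$ steps, together with every instruction sequence of at most $\log n$ bits. At any time, let $y$ denote the lexicographically first listed tuple in $\prod_{i\in R}X_i$. The possible instructions are:
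\begin{enumerate}
\item add $y$ to the pool of $R$ and stop;
\item delete $y_i$ from $X_i$;
\item delete $N[w]$ from all $X_i$ with $i\in R$, where $w$ is the $s$-th vertex of $X_a$ whose closed neighborhood contains the vertices deleted by a specified set of earlier instructions of the second kind.
\end{enumerate}
A round adds $n^{C+O(1)}$ tuples to each pool, so the total time is $2^{O(k)}n^{O(C)}$. We accept if the pool of $[k]$ is nonempty, and such an answer is always correct.

Run this algorithm on an instance, inside $\mathcal M$. We claim that for every $C$-solved set $R$, the restriction $x_R$ enters the pool of $R$. By induction, $x_R$ is listed in some round. Let $X$ show that $R$ is $C$-separable. There is a standard $r$ such that, for $i\in R$ and $a\notin R$, fewer than $r$ vertices of $X_a$ have any given $r$ vertices of $X_i$ in their closed neighborhood.

Suppose $y\ne x_R$. Then $y$ precedes $x_R$, so the choice of $x$ gives $y_i\in N[x_a]$ for some $i\in R$ and $a\notin R$. Delete $y_i$ and charge the pair $(i,a)$. After $r$ charges to this pair, we can name $x_a$ by an instruction of the third kind with $s<r$, and then the pair is never charged again. No deletion affects $x_R$. So a sequence of standard length reaches $y=x_R$, which proves the claim. By Lemma~\ref{lem:key}, the algorithm accepts.

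Fix $k$, and let $\psi(n)$ state that the algorithm accepts every $n$-vertex $P_\ell(t)$-free graph of independence number $k$. We have shown that $\psi$ holds at every nonstandard element of every countable model of PA. By compactness and completeness, PA proves $\forall n\ge n_0\ \psi(n)$ for some standard $n_0$. We compute such an $n_0$ from $k$ by enumerating proofs.

Finally, given an input graph, we consider the subgraph induced by each prefix of its vertex order. We use brute force if it has fewer than $n_0$ vertices, and the algorithm otherwise. If the input has an independent set of size $k$, then some prefix has independence number exactly $k$ and is accepted.
\end{proof}

The rest of the paper proves Lemma~\ref{lem:key}.

\section{Tidy containers and diffuse distributions}

\subsection{Tidy containers}

The \emph{type} of a vertex $v$ is $\{i: vx_i\in E(G)\}$. The type of a vertex set or a rope is the union of the types of its vertices. A \emph{blob} is an infinite clique whose vertices all have the same type. Every infinite vertex set contains a blob.

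A \emph{generic} clique of a blob is a uniformly random $\tau$-subset of it. A generic witness is a uniformly random member of an infinite family of disjoint witnesses. By the K\H{o}v\'ari--S\'os--Tur\'an theorem, infinite subsets of two non-touching sets have infinitesimal edge density. Hence finitely many generic choices can be made so that cliques lying in non-touching sets are apart.

To \emph{homogenize} $X$ by a vertex set $F$ is to keep only those $v\in X_i$ with $N(v)\cap F=N(x_i)\cap F$, for every $i$. For finite $F$ this adds $O(|F|)$ to the cost. For a finite union of blobs it adds the cost of the family of blobs, plus $O(1)$. After homogenizing by a $\tau$-clique or a blob $F$, every list $X_i$ with $i\notin\type(F)$ is apart from $F$.

An index $i$ is \emph{known} in $X$ if $X_i=\{x_i\}$ and no other list meets $N[x_i]$. Known indices are isolated in $D(X)$. Let $\theta(S)$ be the least cost of a container in which all indices of $S$ are known. Then $\theta$ is monotone, is $O(1)$ on singletons, and is subadditive up to $O(1)$.

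Suppose $X$ comes with finitely many blobs, called \emph{anchors}, each assigned to a list that contains it. The \emph{shadow} of an index $a$ is
\[
\sh_X(a)=\{i: \text{some anchor of the list $X_i$ has $a$ in its type}\}.
\]
An anchor of $X_a$ is \emph{proper} if its type is contained in $\sh_X(a)$. This is a symmetry condition: if the anchor is adjacent to $x_i$, then $x_a$ is adjacent to an anchor of $X_i$. We call $X$ \emph{tidy} if:
\begin{itemize}
\item for every index $i$ that is not known, $X_i$ has a proper anchor, its \emph{center}, that is completely adjacent to the rest of $X_i$; and
\item every edge of $D(X)$ has an infinite family of disjoint witnesses, written as $2\tau$-tuples, whose coordinates form $2\tau$ proper anchors.
\end{itemize}
The cost of a tidy container includes its anchors. Its \emph{core} is obtained by homogenizing by all anchors, at additional cost $O(1)$. The next lemma is proved in Appendix~\ref{app:tidy}.

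\begin{lemma}\label{lem:tidy}
Every container $X$ contains a tidy container of cost at most $\cost(X)+O(1)$.
\end{lemma}

An infinite list of a tidy container is a \emph{node}. Given a path of fewer than $\ell$ nodes in which consecutive nodes touch, we obtain a \emph{rope along the path} by taking a $\tau$-clique from each center and a witness for each edge. Within a single tidy container, we always take these from proper anchors.

The touching graph of all nodes has no induced $P_\ell$. Indeed, generic choices would give one rope inside each of the $\ell$ nodes, contrary to Lemma~\ref{lem:rope}. So shortest paths have fewer than $\ell$ vertices in every induced subgraph of this graph. In particular, this holds in $D(X)[T]$ for tidy $X$ and $T\subseteq[k]$.

\subsection{Diffuse distributions}

Let $v\ge1$ and $0<\eta<1$. A random index, or random set of indices, is \emph{$(v,\eta)$-diffuse} if it meets every set $S$ with $\theta(S)\le v$ with probability at most $\eta$.

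\begin{lemma}\label{lem:agm}
There is an absolute constant $\kappa$ with the following property. Let $\mathcal E$ be a family of nonempty sets of at most $\ell$ indices. Either some distribution on $\mathcal E$ is $(v,\eta)$-diffuse, or some set $Z$ with $\theta(Z)\le\kappa v/\eta$ meets every member of $\mathcal E$.
\end{lemma}
\begin{proof}
Suppose there is no such distribution. By the minimax theorem, there is a random set $S$ with $\theta(S)\le v$ that meets each member of $\mathcal E$ with probability at least $\eta$. Let $Z=\{i:\Pr(i\in S)\ge\eta/\ell\}$. This set meets all members of $\mathcal E$, and the possible values of $S$ cover it fractionally with total weight $w=\ell/\eta$.

For each value of $S$, running all programs of length at most $v\log n$ gives a relation of at most $2n^v$ tuples that contains $x_S$. By~\cite{GM}, a join of relations of size at most $b$ with a fractional edge cover of weight $w$ has at most $b^w$ tuples. Apply this to the projections of our relations onto each initial segment of $Z$. We can then enumerate their join on $Z$, one coordinate at a time, in time $n^{O(vw)}$. Naming $x_Z$ in this enumeration gives $\theta(Z)=O(vw)$.
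\end{proof}

A \emph{$(v,\eta)$-reservoir} is a $(v,\eta)$-diffuse distribution on indices whose support $P$ satisfies $\theta(P)\le2\kappa v/\eta$. Take $\kappa$ large. Every set with $\theta>\kappa v/\eta$ has a subset with $\kappa v/\eta<\theta\le2\kappa v/\eta$, and so it supports a reservoir. Starting from any distribution, we can repeatedly subtract a multiple of a reservoir until some coordinate vanishes. This shows:
\begin{quote}
$(*)$ Every distribution on indices is a nonnegative combination of $(v,\eta)$-reservoirs, plus a remainder whose support has $\theta\le\kappa v/\eta$.
\end{quote}

The next lemma lets us replace random solution vertices by cliques.

\begin{lemma}\label{lem:twins}
For all $L$ and $\eta$ there is $c$ with the following property. Let $\cost(X)\le v$, and let $a_1,\dots,a_L$ be independent $(cv,\eta)$-diffuse indices. With probability at least $1-2L\eta$, there are pairwise apart $\tau$-cliques $Q_s\subseteq X_{a_s}$ for $s\in[L]$.
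\end{lemma}
\begin{proof}
Choose rapidly increasing constant multiples $v_1,\dots,v_L,cv$ of $v$. By $(*)$, outside an event of probability $L\eta$, each $a_s$ is drawn from a random $(v_s,\eta)$-reservoir with support $P_s$. Condition on these reservoirs, and put $P_{<s}=\bigcup_{j<s}P_j$.

For $s=L,\dots,1$, we draw $a_s$ and choose $Q_s$ apart from $x_{P_{<s}}$. At step $s$, for each $a\in P_s\setminus P_{<s}$, the set
\[
X_a\setminus N[x_{P_{<s}}\cup Q_{s+1}\cup\dots\cup Q_L]
\]
contains $x_a$. If it is finite, then a standard amount of advice names $x_a$. So the indices $a$ for which it is finite, together with $P_{<s}$, form a set with $\theta\le v_s$. With probability at least $1-\eta$, the index $a_s$ avoids this set, and we can choose $Q_s$.
\end{proof}

As a first application, we remove blobs of large type from almost all components.

\begin{lemma}\label{lem:light}
For every $\eps>0$ there are $c$ and $\eta$ with the following property. Let $\mu$ be a $(c,\eta)$-diffuse distribution, $Y$ a container, and $T\subseteq[k]$. Then there is $P$ with $\theta(P)\le c$ such that at most $c$ components of $D(Y)[T]$ have a list containing a blob $A$ with $\type(A)\cap P=\varnothing$ and $\mu(\type(A))>\eps$.
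\end{lemma}
\begin{proof}
Choose $r,N,1/\eta,v,c$ sufficiently large, in this order, and suppose that no such $P$ exists. Decompose $\mu$ by $(*)$, discard the remainder, and normalize. Draw $N$ reservoirs independently from the resulting mixture, and let $P_1,\dots,P_N$ be their supports.

For each $r$-set $J\subseteq[N]$, consider $P=\bigcup_{j\notin J}P_j$. Choose uniformly one of the more than $c$ components that have a blob as in the statement, and let $A_J$ be such a blob in it. With probability close to one, all chosen components are distinct. In this case, take pairwise apart $\tau$-cliques $Q_J\subseteq A_J$.

Now draw $a_j$ from the $j$-th reservoir, for every $j$. Apply Lemma~\ref{lem:twins} to the container $(V(G),\dots,V(G))$ homogenized by all $Q_J$. With probability close to one, we obtain pairwise apart cliques $R_j$, where $R_j$ is joined to $Q_J$ if $a_j\in\type(A_J)$ and is apart from $Q_J$ otherwise. The latter holds for all $j\notin J$.

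The indices $a_j$ with $j\in J$ are independent of each other and of $A_J$. Each lies in $\type(A_J)$ with probability at least $\eps/2$, so two of them do with probability at least $1/2$. Thus, in some outcome, all of the above holds and a quarter of the sets $J$ have such a pair. Mark these pairs. Lemma~\ref{lem:walk} gives a sequence $R_{j_0},Q_{J_1},R_{j_1},Q_{J_2},\dots$ that contradicts Lemma~\ref{lem:rope}.
\end{proof}

\section{Absence of havens}\label{sec:havens}

A \emph{haven of order $c$ on $T\subseteq[k]$} assigns to each container $X$ of cost at most $c$ a component $\beta(X)$ of $D(X)[T]$ with at least two indices, such that $X'\subseteq X$ implies $\beta(X')\subseteq\beta(X)$.

\begin{theorem}\label{thm:haven}
There is an absolute constant $c^*$ such that no instance has a haven of order $c^*$ on $[k]$.
\end{theorem}

We prove this theorem and Lemma~\ref{lem:key} by a second use of compactness, this time over all instances. We work in a nonstandard extension of the universe~\cite{Gol}, to which all previous definitions and lemmas transfer. To keep the two uses separate, we call a number \emph{bounded} if it is at most some standard integer of this extension, and \emph{unbounded} otherwise. The words finite and infinite keep their transferred meaning. An object is \emph{cheap} if its cost is bounded, and $O(1)$ now denotes a bounded number.

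All index sets, families, and choices below are internal. We use overspill: an internal property of all bounded integers holds up to some unbounded integer. If Theorem~\ref{thm:haven} fails, then some instance in the extension has a haven of unbounded order. For the rest of this section, \emph{haven} means haven of unbounded order.

\subsection{Splitting a haven}

A \emph{gauge} on $T$ is a monotone function $g$ on subsets of $T$ that is subadditive up to $O(1)$, with $g(\varnothing)$ bounded and $g(T)$ unbounded. It \emph{splits} if, for some cheap $X$ and some union $S$ of components of $D(X)[T]$, both $g(S)$ and $g(T\setminus S)$ are unbounded.

\begin{lemma}\label{lem:gauge}
If $g$ does not split, then for every cheap $X$ there is a unique component $\gamma(X)$ of $D(X)[T]$ with $g(T\setminus\gamma(X))$ bounded. Either $\gamma$ extends to a haven, or $\gamma(X)$ is a singleton for some cheap $X$.
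\end{lemma}
\begin{proof}
For every $X$, let $\gamma(X)$ be a component maximizing $g$. Let $X$ be cheap. If $g(\gamma(X))$ were bounded, then adding components until their union reaches $g(T)/2$ would split $g$. So $g(\gamma(X))$ is unbounded, and $g(T\setminus\gamma(X))$ is bounded. Hence $\gamma$ is monotone on cheap containers, and overspill gives the last statement.
\end{proof}

For a haven $\beta$ on $T$, let $\rho(S)$ be the least cost of a container $X$ with $\beta(X)\cap S=\varnothing$, or the order of $\beta$ plus one if there is none. This is a gauge on $T$, and $\rho\le\theta$. A haven $\beta'$ on a subset of $T$ is \emph{inside} $\beta$ if $\beta'(X)\subseteq\beta(X)$ for all cheap $X$. If $T'\subseteq T$ carries a haven inside $\beta$, then so does every set between $T'$ and $T$. So does $T'\setminus\{i\}$, since we can make $i$ known.

\begin{lemma}\label{lem:union}
Let $\beta$ be a haven on $T$, and let $N_1,\dots,N_\ell\subseteq T$ be pairwise disjoint. Then some $T\setminus N_j$ carries a haven inside $\beta$.
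\end{lemma}
\begin{proof}
Suppose not, and start with $S=S'=T$. For each $j$ in turn, we shrink $S$ and $S'$, keeping $\rho(S)$ and $\rho(S')$ unbounded, so that $D(X)[T\setminus N_j]$ has no $S$--$S'$ path for some cheap $X$.

If $\rho(S\cap N_j)$ is unbounded, replace $S$ by $S\cap N_j$. Otherwise $\rho(S\cap\cdot)$ is a gauge on $T\setminus N_j$. It splits, since Lemma~\ref{lem:gauge} would otherwise give a haven inside $\beta$. Let $R$ be one side of the split. Restrict $S'$ to $R$ or to its complement, whichever keeps $\rho(S')$ unbounded, and restrict $S$ to the opposite side.

Finally, take a cheap tidy $X$ contained in all $\ell$ containers used. The component $\beta(X)$ meets both $S$ and $S'$. So it contains an $S$--$S'$ path with fewer than $\ell$ vertices. This path avoids some $N_j$, a contradiction.
\end{proof}

\subsection{Sources and targets}

Let $u\le U$ be unbounded. From now on, \emph{diffuse} means $(U^2,u^{-1/2})$-diffuse. A \emph{$p$-source} consists of at most $p$ fixed tidy containers $X^s$ of cost at most $2U$, each with a diffuse random index $a_s$. These indices may be dependent. The \emph{shadow} of the source is the random set $\bigcup_s\sh_{X^s}(a_s)$.

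Fix $T\subseteq[k]$. A \emph{$p$-target} in a tidy container $W$ of cost at most $2U$ is a union of at most $p$ numbered \emph{parts}. Either the parts are fixed components of $D(W)[T]$, or they are the sets $T\cap\sh_W(a_s)$ for a $p$-source all of whose containers equal $W$.

\begin{lemma}\label{lem:zigzag}
For every bounded $p$ and standard $\delta>0$ there are bounded $r,h$, depending only on $p,\delta,\ell,t$, such that the following two conditions cannot both hold for any container $Y$ and set $T$.
\begin{enumerate}
\item[(a)] For every $P$ with $\theta(P)\le h$ and every union $E$ of at most $h$ components of $D(Y)[T]$, we are given an \emph{option}: a tidy $W\subseteq Y$ in which $P$ is known, and a $p$-target in $W$ that never meets $E$.
\item[(b)] For every $r$-tuple of options, there is a $p$-source whose containers are contained in all $r$ containers $W$, and whose shadow meets each of the $r$ targets, sampled independently, with probability at least $\delta$.
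\end{enumerate}
\end{lemma}

\begin{proof}
Choose $r>2p^2/\delta$, and then $N,1/\eps,h$ sufficiently large, in this order. Suppose (a) and (b) hold, and fix a source for each tuple of options.

\emph{The experiment.} Let $\pi$ be a distribution on options. Draw $N$ options independently from $\pi$, and sample their targets. For each $r$-set $J\subseteq[N]$, independently sample the source of the options in $J$. If its shadow meets the target of $j\in J$, we call $(J,j)$ a \emph{link}. We record the least common index, called the \emph{location} of the link. We also record a part of the target containing the location, and a position $s$ of the source whose shadow contains it.

Let $\mu_\pi$ be the normalized expected counting measure of the sampled indices $a_s$, over all sources and targets. It is diffuse. For a component $K$ of $D(Y)[T]$, let $\zeta_\pi(K)$ be the probability that some link is located in $K$. Both quantities are continuous in $\pi$.

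\emph{Choosing $\pi$.} An option with container $W$ is \emph{admissible} for $\pi$ if every component $K$ of $D(Y)[T]$ that its target can meet satisfies two conditions: $\zeta_\pi(K)\le\eps$, and $\mu_\pi(\type(A))\le\eps$ for every blob $A\subseteq W_i$ with $i\in K$. At most $rN^r/\eps$ components have $\zeta_\pi>\eps$. So Lemma~\ref{lem:light} and (a) give an admissible option for every $\pi$.

For each option, admissibility is a closed condition on $\pi$. Thus the map sending $\pi$ to the set of distributions on its admissible options has nonempty convex values and a closed graph. By Kakutani's theorem~\cite{Kak}, every such map on a finite-dimensional simplex has a fixed point. Let $\pi$ be a fixed point. Then $\zeta_\pi(K)\le\eps$ for every $K$, because no link can be located in a component that violates this bound.

\emph{Connectors.} Suppose that links $(J,j)$ and $(J',j)$ use the same part and have locations $i$ and $i'$. Let $W$ be the container of option $j$. Their \emph{connector} is the following family of anchors. It begins with an anchor in list $i$ of the recorded container of source $J$, whose type contains the recorded sampled index. It ends with the corresponding anchor for $J'$ in list $i'$. It also contains the centers of $W_i$ and $W_{i'}$, which are joined to these two anchors. The centers are connected in one of two ways.
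\begin{itemize}
\item If the part is a component, add the anchors for a rope along a shortest $i$--$i'$ path in it.
\item If the part is $T\cap\sh_W(a)$, add anchors of $W_i$ and $W_{i'}$ that have $a$ in their types. A clique standing in for $x_a$ will join them.
\end{itemize}
A connector has $O(\ell\tau)$ anchors. They lie in lists of $W$, within the components of $D(Y)[T]$ containing $i$ and $i'$. By admissibility, each of their types has $\mu_\pi$-measure at most $\eps$.

Data belonging to disjoint subsets of $[N]$ are independent. Also, the distribution of each sampled index is at most $p(N+N^r)\mu_\pi$. As $\eps$ is small, the following therefore hold with probability at least $1-\delta/10$.
\begin{enumerate}
\item No anchor in a connector for $(J,j),(J',j)$ has in its type an index sampled by a target $j''\notin J\cup J'$, or by a source $J''$ disjoint from $J\cup J'$.
\item Links of disjoint sets $J,J''$ are located in different components of $D(Y)[T]$.
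\end{enumerate}
Given the options, let $X$ be the intersection of the cores of all containers in the experiment. Its cost is $O(U)$. By Lemma~\ref{lem:twins}, the following also holds with probability at least $1-\delta/10$.
\begin{enumerate}
\item[3.] For every selection of at most one sampled index $a$ from each source and target, the lists $X_a$ contain pairwise apart $\tau$-cliques.
\end{enumerate}
We call these cliques \emph{stand-ins}. A stand-in for $x_a$ is joined to all anchors with $a$ in their type, and is apart from all other anchors.

\emph{The path.} Each $J$ has at least $\delta r/2>p^2$ links with probability at least $\delta/2$. Two of these links then share both the source position and the part number. Hence there is an outcome satisfying 1--3 in which a $\delta/(4p)$ fraction of the sets $J$ have such a pair, all with the same part number. Mark these pairs, and apply Lemma~\ref{lem:walk} with $L=2\ell+1$.

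For $s\le2\ell$, form a rope $Q_s$ from the stand-in for the marked position of $J_s$, generic cliques and witnesses from the connector of $(J_s,j_s),(J_{s+1},j_s)$, and the stand-in for target $j_s$ if one is needed. Consecutive ropes are joined. If $|s-s'|\ge3$, then $J_s\cup J_{s+1}$ and $J_{s'}\cup J_{s'+1}$ are disjoint, so 1--3 make $Q_s$ and $Q_{s'}$ apart. The ropes $Q_{2s-1}\cup Q_{2s}$ contradict Lemma~\ref{lem:rope}.
\end{proof}

\subsection{Extending a path of ropes}

The next lemma provides one step of Gy\'arf\'as' argument.

\begin{lemma}\label{lem:step}
Let $T,F\subseteq T^+\subseteq[k]$, let $\beta$ be a haven on $T$, and let $B$ be a cheap container. Suppose that for every cheap $X$, the component of $D(X)[T^+]$ containing $\beta(X)$ meets $F$. Then there are a rope $Q$ and a clique $Q^*\in Q$ such that:
\begin{enumerate}
\item[(i)] each clique of $Q$ lies in a list $B_i$ with $i\in T^+$, and one lies in a list $B_i$ with $i\in F$;
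\item[(ii)] the vertices of $Q^*$ have a common type, which meets $\beta(X)$ for every cheap $X$;
\item[(iii)] $T\setminus\type(Q)$ carries a haven inside $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:haven}, assuming Lemma~\ref{lem:step}]
Start with a haven on $[k]$, with $T_{-1}=T_0=F=[k]$, and with $B=(V(G),\dots,V(G))$. At step $s$, apply the lemma with $T^+=T_{s-2}$ and $T=T_{s-1}$ to obtain $Q_s$ and $Q_s^*$. Put $T_s=T_{s-1}\setminus\type(Q_s)$ and $F=T_{s-1}\cap\type(Q_s^*)$, homogenize $B$ by $Q_s$, and pass to the haven from (iii). By (ii), the hypothesis of the lemma holds again. By (i), the rope $Q_s$ is joined to $Q_{s-1}$ and apart from all earlier ropes. After $\ell$ steps, this contradicts Lemma~\ref{lem:rope}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
By overspill, choose an unbounded $u$ such that, for $U=u^{2\ell}$, the haven has order at least $U^5$ and the hypothesis holds up to cost $U^5$. A proper anchor $A$ is \emph{heavy} if $\rho(\type(A))\ge u$.

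A \emph{candidate} is a pair $(X,e)$, where $X\subseteq B$ is tidy of cost at most $2U$, and $e$ is a path of fewer than $\ell$ indices in $D(X)[T^+]$ from $F$ to an index whose list has a heavy anchor. Its \emph{shadow} is $\bigcup_{a\in e}\sh_X(a)$. A rope along $e$, extended by a clique $Q^*$ from the heavy anchor, satisfies (i) and (ii). Its type lies in the shadow, because it uses only proper anchors. So we may assume, for a contradiction, that
\begin{quote}
$(\dagger)$ no subset of $T$ that avoids the shadow of some candidate carries a haven inside $\beta$.
\end{quote}

We first show that candidates are plentiful.

\begin{claim}\label{cl:supply}
For every $W$ of cost at most $U$, there are a tidy $X\subseteq W$ of cost at most $\cost(W)+O(1)$ and a $(U^2,1/u)$-diffuse distribution on the paths $e$ for which $(X,e)$ is a candidate.
\end{claim}
\begin{proof}
Choose tidy containers $X^1,\dots,X^{\ell+1}\subseteq W\cap B$ of cost at most $\cost(W)+O(1)$, each contained in the core of the previous one. Suppose none of them works. By Lemma~\ref{lem:agm}, a set $Z$ with $\theta(Z)\le U^3$ meets the paths of all their candidates.

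For $\rho(N)\le U^4$, let $H(s,N)$ be the component of $D(X^s)[T\setminus N]$ that contains $\beta(X^s\cap X')$, where $X'$ has cost at most $U^4$ and $\beta(X')\cap N=\varnothing$. Intersecting containers shows that $H(s,N)$ does not depend on $X'$, and that it shrinks as $s$ and $N$ grow. Making $Z$ known and using the hypothesis, we find a path from $F$ to $H(s,Z)$ in $D(X^s)[T^+\setminus Z]$. Hence no list of $X^s$ in $H(s,Z)$ has a heavy anchor.

We now build ropes $Q_1,\dots,Q_\ell$. Put $N_{-1}=N_0=Z$, $N_s=N_{s-1}\cup\type(Q_s)$, and $H_s=H(s,N_{s-2})$. Choose $i_0\in H_1$. At step $s$, choose $i_s\in H_{s+1}\subseteq H_s$, and let $Q_s$ be a rope in $X^s$ along a shortest $i_{s-1}$--$i_s$ path in $H_s$. It uses no heavy anchor, so $\rho(N_s)\le U^3+O(u)$ and the construction can continue. Consecutive ropes are joined in list $i_s$. Moreover, $Q_s$ lies in the cores of the earlier containers, in lists outside $N_{s-2}$. It is therefore apart from $Q_1,\dots,Q_{s-2}$, contrary to Lemma~\ref{lem:rope}.
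\end{proof}

Fix such a distribution for each $W$, and regard it as an $\ell$-source $\sigma(W)$. A set $S$ is \emph{$v$-blocking} if there is a container $W'$ of cost at most $2v$, its \emph{certificate}, such that for every $W\subseteq W'$ of cost at most $vu$, the shadow of $\sigma(W)$ meets $S$ with probability at least $1/2$. Define \emph{weakly $v$-blocking} in the same way, with certificate cost at most $v\sqrt u$ and probability at least $1/4$.

Put $v_j=u^{2(\ell-j)+1}$ for $j\in[\ell]$. Let $h\ge\ell$ be given by Lemma~\ref{lem:zigzag} for $(p,\delta)=(\ell^2,1/2)$, and let $h'$ be given by it for $(p,\delta)=(h,1/4)$.

\begin{claim}\label{cl:round}
For every cheap $Y_0$ there are a cheap $Y_1\subseteq Y_0$, a value $v\in\{v_2,\dots,v_\ell\}$, and a function $\Gamma$ with the following property. For every cheap $X\subseteq Y_1$, the set $\Gamma(X)$ is weakly $v$-blocking, lies in $\beta(Y_0)\setminus\beta(Y_1)$, and meets at most $h$ components of $D(X)[T]$.
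\end{claim}
\begin{proof}
Choose a maximal $T'\subseteq\beta(Y_0)$ on which the shadows of some $\ell$ candidates, not necessarily distinct, are pairwise disjoint. By Lemma~\ref{lem:union} and $(\dagger)$, the set $T'$ carries no haven inside $\beta$. In particular, $T'\ne\beta(Y_0)$. Add one more index of $\beta(Y_0)$ to obtain $T''$. This set still carries no haven inside $\beta$, and no $\ell$ candidates have pairwise disjoint shadows on $T''$.

\emph{Step 1: few components are blocking.} Let $\mathsf A_j$ be the following statement: every $W$ of cost at most $v_j$ contains containers $W_1,\dots,W_j$ of cost at most $U$ such that independent samples of $\sigma(W_1),\dots,\sigma(W_j)$ have pairwise disjoint shadows on $T''$ with probability at least $4^{1-j}$. Then $\mathsf A_1$ holds and $\mathsf A_\ell$ fails. Choose $j$ such that $\mathsf A_j$ holds and $\mathsf A_{j+1}$ fails at some container $W^*$. Put $v=v_{j+1}$, so that $v_j=vu^2$.

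We show that for every cheap $Y$, some union of at most $h$ components of $D(Y)[T'']$ is $v$-blocking. Suppose not, and consider $P,E$ as in Lemma~\ref{lem:zigzag}, applied to $T''$. Intersect $W^*\cap Y$ with a cheap container in which $P$ is known. The result is not a certificate for $E$. So it contains some $W$ of cost at most $vu$ such that the shadow of $\sigma(W)$ avoids $E$ with probability greater than $1/2$. Conditioning $\sigma(W)$ on this event gives an option.

For $r$ options, apply $\mathsf A_j$ to the intersection of their containers, and condition on disjointness. This gives an $\ell^2$-source. By Lemma~\ref{lem:zigzag}, one of these sources misses one of its targets with probability greater than $1/2$. Undoing both conditionings, we obtain $j+1$ pairwise disjoint shadows on $T''$ with probability at least $\frac12\cdot4^{1-j}\cdot\frac12=4^{-j}$. All containers involved lie in $W^*$, a contradiction.

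\emph{Step 2: following the components.} A tuple in $(T'')^h$ \emph{survives} $Y$ if the components of $D(Y)[T'']$ containing its entries have a $v$-blocking union. Survival is preserved when $Y$ grows. For a family $\mathcal A$ of tuples, let $g(\mathcal A)$ be the least cost of a container that no tuple of $\mathcal A$ survives, capped at $u$. This function is subadditive up to $O(1)$. Call $\mathcal A$ \emph{large} if $g(\mathcal A)$ is unbounded. By Step~1, the family of all tuples is large.

For large $\mathcal A$, each position $b\in[h]$ defines a gauge $S\mapsto g(\{z\in\mathcal A:z_b\in S\})$ on $T''$. Call $b$ \emph{settled} if this gauge does not split. Settled positions remain settled in large subfamilies. Choose a large $\mathcal A$ with as many settled positions as possible. Let $\Gamma(X)$ be the union of the components $\gamma_b(X)$ given by Lemma~\ref{lem:gauge} for the settled positions. No $\gamma_b$ is a haven inside $\beta$, and a single index can be made known. So some cheap $Y_1\subseteq Y_0$ satisfies $\Gamma(Y_1)\cap\beta(Y_1)=\varnothing$.

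\emph{Step 3: the settled positions suffice.} Suppose $\Gamma(X)$ is not weakly $v$-blocking for some cheap $X\subseteq Y_1$. Unsettled positions split in every large subfamily of $\mathcal A$. Given two large subfamilies and an unsettled position in each, split the first position. Restrict the second subfamily to a side on which it stays large, and the first subfamily to the opposite side. Start with $h'+1$ copies of $\mathcal A$, and do this for all pairs of copies and unsettled positions. We obtain $h'+1$ large subfamilies and a cheap $Y\subseteq X$ such that no component of $D(Y)[T'']$ contains unsettled entries from two of them.

We apply Lemma~\ref{lem:zigzag} to $Y$ and $T''$, with constant $h'$. Given $P,E$, choose a cheap tidy $W\subseteq Y$ in which $P$ is known, and a subfamily whose unsettled entries avoid $E$. The tuples of this subfamily whose settled entries all lie in $\Gamma(X)$ still form a large family. So one of them survives $W$. As the target, take the components of $D(W)[T'']$ containing its unsettled entries. The union of this target with $\Gamma(X)$ is $v$-blocking.

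Given $r$ options, intersect their containers and certificates, at cost $O(v)$. The result is not a weak certificate for $\Gamma(X)$. So it contains some $W$ of cost at most $vu$ for which the shadow of $\sigma(W)$ meets $\Gamma(X)$ with probability less than $1/4$. This shadow meets each of the $r$ targets with probability at least $1/4$, contrary to Lemma~\ref{lem:zigzag}.
\end{proof}

Apply Claim~\ref{cl:round} repeatedly, $\ell(h'+1)$ times. We obtain cheap containers $Y_0\supseteq Y_1\supseteq\cdots$ and functions $\Gamma_1,\Gamma_2,\dots$. Keep $h'+1$ rounds with the same value $v$, and let $Y$ be the last container. The sets $\beta(Y_{s-1})\setminus\beta(Y_s)$ are pairwise disjoint unions of components of $D(Y)[T]$.

We apply Lemma~\ref{lem:zigzag} once more, to $Y$ and $T$. Given $P,E$, choose a kept round $s$ for which $\beta(Y_{s-1})\setminus\beta(Y_s)$ avoids $E$. Take a cheap tidy $W\subseteq Y$ in which $P$ is known. As the target, take the components of $D(W)[T]$ that meet $\Gamma_s(W)$. This target is weakly $v$-blocking. Given $r$ options, the intersection $W'$ of their containers and certificates has cost $O(v\sqrt u)\le vu$. So the shadow of $\sigma(W')$ meets each target with probability at least $1/4$. This contradiction proves the lemma.
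\end{proof}

\section{Proof of the key lemma}\label{sec:key}

Suppose Lemma~\ref{lem:key} fails. Then the nonstandard extension contains an instance in which $[k]$ is not $C$-solved, for some unbounded $C$. A set of indices is \emph{hard} if it is $c$-separable for some bounded $c$ and is not $C$-solved. Two sets \emph{overlap} if their intersection is hard.

A \emph{block} is a pair $(X,K)$, where $X$ is a cheap tidy container and $K$ is a component of $D(X)$ with at least two indices. Its nodes are the lists $X_i$ with $i\in K$, and its cost is that of $X$. A \emph{sub-block} is a block $(X',K')$ with $X'\subseteq X$ and $K'\subseteq K$. For blocks, hardness and overlap refer to the index sets, and touching refers to some pair of nodes. We use three observations.

\begin{enumerate}
\item[(H1)] A hard set $S$ overlaps some component of $D(X)$, for every cheap $X$. Indeed, refine $X$ so that $S$ is a union of components. If all of them were solved, then adding them one at a time would solve $S$.
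\item[(H2)] Overlapping blocks have a common hard sub-block, by (H1). Therefore they touch.
\item[(H3)] For bounded $m$, every hard set overlaps $m$ components of $D(X)$ for some $X$ of cost $O(m)$, with an absolute implied constant. Indeed, if it overlapped only one component for every container of cost at most $c^*$, these components would form a haven of order $c^*$. So Theorem~\ref{thm:haven} splits it in two, and we can repeat this.
\end{enumerate}

Put $\delta_0=1/(2(\ell q\tau)^2)$. A vertex is \emph{dense} to a blob $A$ if it has at least $\delta_0|A|$ neighbors in $A$. A block \emph{evades} $A$ if only finitely many vertices in its nodes are dense to $A$. This property passes to sub-blocks.

\begin{lemma}\label{lem:evade}
There are an absolute constant $c_0$ and a hard block $Z_0$ with the following property. Let $Z$ be a hard sub-block of $Z_0$, and let $A$ be a cheap blob in a node of $Z_0$ that touches no node of $Z$. Then some block of cost at most $c_0$ overlaps $Z$ and evades $A$.
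\end{lemma}
\begin{proof}
Choose absolute constants $r,N,c_0$ sufficiently large, in this order, and suppose no hard block works. We obtain nested hard blocks $Z_0,\dots,Z_N$ and cheap blobs $A_1,\dots,A_N$ such that $A_j$ lies in a node of $Z_{j-1}$, touches no node of $Z_j$, and is evaded by no block of cost at most $c_0$ that overlaps $Z_j$.

Immediately after choosing $Z_j$, we homogenize its container by $A_j$ and pass to a hard sub-block. This ensures that every index lies in the types of at most two of the blobs. To see this, let $i\in\type(A_j)$. If $i$ belongs to $Z_j$, or does not belong to $Z_{j-1}$, then its list does not touch $A_j$. The homogenized list is then finite, so $i$ becomes known and lies in no later type. In the remaining case, $i$ belongs to no later block, and it becomes known the next time it occurs.

By (H3), choose a container $X$ with distinct components $K_J$ that overlap $Z_N$, one for each $r$-set $J\subseteq[N]$. Draw generic cliques $Q_j\subseteq A_j$. Homogenize $X$ by the cliques $Q_j$ with $j\notin J$, make the result tidy, and choose a block $Z^J$ of it within $K_J$ that overlaps $Z_N$. Its cost is at most $c_0$. So for each $j\in J$, some node of $Z^J$ contains a blob $A_{J,j}$ of vertices dense to $A_j$.

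We retain only these blobs and the connected system of lists, centers, and witness families of $Z^J$. These data can be chosen as a function of $(Q_j)_{j\notin J}$ that is coded in $\mathcal M$, by maximizing the size of the smallest clique involved. Thus the probabilities below are defined in $\mathcal M$.

For each $j\in J$ independently, with probability at least $\delta_0^\tau/3$, at least a $\delta_0^\tau/3$ fraction of $A_{J,j}$ is completely adjacent to $Q_j$. So there is an outcome in which the $Q_j$ are pairwise apart and a quarter of the sets $J$ contain two such elements $j,j'$. Mark this pair. Along a shortest path in $Z^J$, we obtain a generic rope $R_J$ joined to both $Q_j$ and $Q_{j'}$.

Let $J^+$ consist of $J$ and the at most $2\ell$ elements $j''$ for which $\type(A_{j''})$ meets this path. By homogenization, $R_J$ is apart from $Q_{j''}$ for all $j''\notin J^+$. The ropes $R_J$ lie in different components of $D(X)$, so they are pairwise apart. Lemmas~\ref{lem:walk} and~\ref{lem:rope} now give a contradiction.
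\end{proof}

The next lemma is an uncrossing argument of the kind familiar from minimal separators. A family of blocks is \emph{connected} if it is connected under touching. A block touches a family if it touches one of its members.

\begin{lemma}\label{lem:stuck}
Let $c_1$ be a sufficiently large absolute constant, and let $Z$ be a hard block. Let $\mathcal Z$ be the family of its sub-blocks of cost at most $\cost(Z)+c_1$. There are a hard $Z'\in\mathcal Z$ and a connected $\mathcal B\subseteq\mathcal Z$ not touching $Z'$ with the following property. Among any two non-touching members of $\mathcal Z$ that overlap $Z'$, at least one touches $\mathcal B$.
\end{lemma}
\begin{proof}
Consider pairs $(\Omega,\mathcal B)$, where $\mathcal B\subseteq\mathcal Z$ is nonempty and connected, $\Omega$ is a component of the family of members of $\mathcal Z$ not touching $\mathcal B$, and $\Omega$ contains a hard block. Such pairs exist by (H3). Choose one that minimizes the number of distinct index sets of hard blocks in $\Omega$. This is an internal choice, since a member of $\mathcal Z$ is hard exactly when it is not $C$-solved.

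Suppose $\Omega$ contains non-touching hard blocks $K_1,K_2$. Let $\Omega_1$ be the component of $K_1$ among the members not touching $K_2$. If no member of $\Omega_1$ touches $\mathcal B$, then $\Omega_1\subseteq\Omega$. By (H2), it has no block with the index set of $K_2$, so $(\Omega_1,\{K_2\})$ is a better pair.

Otherwise $\mathcal B\subseteq\Omega_1$. The component $\Omega_2$ of $K_2$ among the members not touching $\Omega_1$ then lies in $\Omega$. It has no block with the index set of $K_1$, so $(\Omega_2,\Omega_1)$ is a better pair.

Thus any two hard blocks in $\Omega$ touch. Let $Z'$ be one of them. A member of $\mathcal Z$ that overlaps $Z'$ and does not touch $\mathcal B$ is hard and lies in $\Omega$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Start with $Z_0$ from Lemma~\ref{lem:evade}, and choose an absolute $c_1$ that is large compared with $c_0$. For $i=1,\dots,\ell$, apply Lemma~\ref{lem:stuck} to $Z_{i-1}$ to obtain $Z_i$ and $\mathcal B_i$.

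We construct paths $\Lambda_\ell,\dots,\Lambda_1$ in this order, each of fewer than $\ell$ nodes. Each path starts where the previous one ends. For each of their edges, we fix an infinite family of disjoint witnesses whose coordinates are cheap blobs. To find one, take at most $\log n$ witnesses from a greedy packing, and specify a subfamily given by Ramsey's theorem. These blobs and the centers of the nodes are the \emph{blobs of the path}. In total there are at most $\ell^2(2\tau+1)$ of them.

Before constructing $\Lambda_i$, we maintain the following invariant. All existing paths consist of nodes of sub-blocks of $Z_i$. There are non-touching hard sub-blocks $Z,Z'$ of $Z_i$ such that the latest path ends at a node of $Z$, no other path touches $Z$, and no path touches $Z'$. For $i=\ell$ there are no paths yet. In this case (H3) provides $Z$ and $Z'$, and we start at any node of $Z$.

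Apply Lemma~\ref{lem:evade} successively to the blobs of $\Lambda_\ell,\dots,\Lambda_{i+2}$, starting from $Z$ and passing to a common hard sub-block each time. Split the final sub-block into four by (H3). Do the same starting from $Z'$. Intersect the containers supplied by Lemma~\ref{lem:evade} and (H3) with the container of $Z_{i-1}$, and make the result tidy. We obtain a container of cost at most $\cost(Z_{i-1})+c_1$. It has four blocks overlapping $Z$ and four blocks overlapping $Z'$, all of which evade the blobs above.

By Lemma~\ref{lem:stuck}, at most one of these blocks fails to touch $\mathcal B_i$. So we can choose three distinct ones, $R,R',R''$, such that $R$ overlaps $Z$, both $R'$ and $R''$ overlap $Z'$, and both $R$ and $R'$ touch $\mathcal B_i$. Let $\widehat Z$ be a common hard sub-block of $Z'$ and $R'$, and let $\widehat Z'$ be one of $Z'$ and $R''$. The nodes of
\[
Z,\quad R,\quad \mathcal B_i,\quad R',\quad \widehat Z
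\]
form a connected family. Let $\Lambda_i$ be a shortest path in this family from the current end to a node of $\widehat Z$. The blocks $\widehat Z,\widehat Z'$ restore the invariant.

The nodes of $Z$, $\mathcal B_i$, and $\widehat Z$ touch none of $\Lambda_\ell,\dots,\Lambda_{i+2}$, and $R,R'$ evade the blobs of these paths. So two blobs of non-consecutive paths have edge density at most $\delta_0$, up to an infinitesimal. Choose a generic rope along each path. By the choice of $\delta_0$ and a union bound, with positive probability all non-consecutive ropes are apart. Consecutive ropes are joined, since they use a common center. This contradicts Lemma~\ref{lem:rope}.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:tidy}}\label{app:tidy}

\begin{proof}
We work in a single instance, so standard refers to $\mathcal M$. Put $d=2\tau+2$.

\emph{Making $x$ typical.} Start with $Y=X$. Suppose some program of length $b\ge1$ computes from $(G,Y)$, in $n^{d+1}$ steps, a container within $Y$ whose product of list sizes is smaller by a factor of at least $2^{kb}$. Then replace $Y$ by this container, and repeat as long as possible. The product is initially at most $n^k$, so the programs used have total length at most $\log n$. Hence the final $Y$ has cost at most $\cost(X)+O(1)$.

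Call an object \emph{simple} if a standard program computes it from $(G,Y)$ in a standard multiple of $n^d$ steps. For a container $Y'\subseteq Y$, call a pair $(a,i)$ of indices with infinite lists \emph{rich} if $|N(x_a)\cap Y'_i|\ge\delta|Y_i|$ for some standard $\delta>0$.

Choose a simple $Y'\subseteq Y$ that minimizes the sum of four quantities: the number of infinite lists, the number of edges of $D(Y')$, the number of rich pairs, and the sum of the independence numbers of the lists. Each is monotone, so none changes in a simple container within $Y'$. We may assume that all indices with finite lists are known in $Y'$.

\emph{Finite anchors.} Fix a standard $j$. Take standard integers $m$ and $s$ sufficiently large, in this order. From each infinite $Y'_a$, keep the vertices that have fewer than $2^{-s}|Y_i|$ neighbors in every infinite $Y'_i$ for which $(a,i)$ is not rich. This gives a simple container $Y''$.

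Let $F_a$ consist of the first $m$ vertices of the infinite list $Y''_a$. Every $v\in F_a$ is adjacent to $x_a$. Indeed, if $v=x_a$, we could make the list finite. If $v\notin N[x_a]$, deleting $N[v]$ would lower the independence number of the list. Let $Y'''$ be the simple container that keeps, in each infinite $Y''_a$, the vertices completely adjacent to $F_a$. For each edge of $D(Y''')=D(Y')$, greedily choose $m$ disjoint witnesses in $Y'''$.

Each vertex $v$ chosen so far is computed by a program of length $O(\log s)$, where the standard implied constant does not depend on $s$. Suppose $v$ was chosen in list $a$ and is adjacent to $x_i$, but $(a,i)$ is not rich. Replacing $Y_i$ by $N(v)\cap Y'_i$ then shrinks $Y$ by a factor of $2^s$. For large $s$, this contradicts the choice of $Y$. So $(a,i)$ is rich for every $i\in\type(v)$.

For each rich pair $(a,i)$, we also name $m$ neighbors of $x_a$ in $Y'''_i$. Each takes $O(\log\log n)$ bits. Indeed, for a suitable standard $\delta>0$, the greedy algorithm finds $O(\log n)$ new vertices of $Y'''_i$ that hit every neighborhood containing at least $\delta|Y_i|$ vertices of $Y'''_i$. We name a neighbor of $x_a$ among them.

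By Ramsey's theorem, we can shrink each $F_a$ and each set of named neighbors to a $j$-clique of constant type. Likewise, we shrink each witness family to $j$ witnesses whose coordinates are cliques of constant type. All additional advice has length $o(\log n)$. So the whole configuration has cost at most $\cost(Y)+O(1)$, with an absolute constant independent of $j$.

\emph{Infinite anchors.} The graph $D(Y')$ and the set of rich pairs are fixed finite data. Hence the existence of a configuration with these adjacencies, type restrictions, and cost is a property of $j$ that is definable in $\mathcal M$. By overspill, it holds for some infinite $j$. Take the cliques of this configuration as anchors, with the cliques corresponding to the sets $F_a$ as centers. Each infinite list of the final container consists of its center and all vertices of $Y'_a$ completely adjacent to it. The graph of this container is $D(Y')$. The named neighbors put $i$ into the shadow of $a$ whenever $(a,i)$ is rich. So the centers and the witness anchors are proper, and the container is tidy.
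\end{proof}

\end{document}
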